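\documentclass[12pt,reqno]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{clly}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cO}{\mathcal O}
\newcommand{\cK}{\mathcal K}
\newcommand{\cC}{\mathcal C}
\newcommand{\cA}{\mathcal A}

\title{The $C^r$ density of singular hyperbolicity\\ among partially hyperbolic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A three-dimensional flow is {\em singular hyperbolic} if each of its chain recurrence classes is either a hyperbolic closed orbit or a partially hyperbolic set with hyperbolic singularities and volume expanding central direction. Palis conjectured that these flows are $C^r$ dense away from homoclinic tangencies, and this is known for $r=1$. We prove it for every $1\leq r\leq\infty$ among the flows whose classes are partially hyperbolic with orientable central direction. Nothing is assumed about the eigenvalues of the singularities or the smoothness of the stable foliation. In the same setting we deduce that the number of attractors is typically finite, that only Lorenz-like singularities can be $C^r$ stably non isolated, and that $C^r$ structural stability implies Axiom A.
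\end{abstract}

\section{Introduction}

Morales, Pacifico and Pujals \cite{mpp} proved that the $C^1$ robust singular attractors of three-dimensional flows are singular hyperbolic. Morales \cite{mo} studied what singular hyperbolicity implies after a $C^r$ perturbation: the number of attractors stays bounded, and some singularity stays non isolated in the nonwandering set. It is natural to ask the converse question. Is singular hyperbolicity the only way in which such behavior can resist $C^r$ perturbations? Palis \cite{pa} conjectured that it is, as long as homoclinic tangencies are absent: every three-dimensional flow should be a $C^r$ limit of singular hyperbolic flows or of flows with a tangency.

Crovisier and Yang \cite{cy} proved the conjecture for $r=1$, after Arroyo and Rodriguez Hertz \cite{arh} and Gan and Yang \cite{gy}; see also \cite{mp}. The proof has two halves. Away from tangencies the classes of a generic flow are partially hyperbolic, and for a generic flow partial hyperbolicity implies singular hyperbolicity. The second half depends on $C^1$ perturbation lemmas. For $r\geq2$ it was known, as far as we are aware, only in special situations. These include classes without singularities \cite{arh}, flows on orientable surfaces \cite{pe}, and a neighborhood of Rovella's contracting Lorenz attractor \cite{ro}, where a smooth stable foliation is available. We prove the second half for every $r$ when the central direction is orientable.

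We now give the definitions. Let $M$ be a closed $3$-manifold and let ${\mathcal X}^r(M)$, $1\leq r\leq\infty$, be the space of $C^r$ vector fields on $M$. We identify $X$ with its flow $X_s$. A {\em closed orbit} is a singularity or a periodic orbit, and a {\em class} is a chain recurrence class. A compact invariant set $\Lambda$ is {\em partially hyperbolic} if it has a continuous invariant splitting $E^s\oplus E^c$, with $\dim E^s=1$, and constants $C,\lambda>0$ such that
$$
\|DX_s|E^s_x\|\leq Ce^{-\lambda s},\qquad
\|DX_s|E^s_x\|\cdot\|(DX_s|E^c_x)^{-1}\|\leq Ce^{-\lambda s}
$$
for $x\in\Lambda$ and $s\geq0$. The {\em central direction} $E^c$ is {\em volume expanding} if $|\det DX_s|E^c_x|\geq C^{-1}e^{\lambda s}$. A class is {\em singular hyperbolic} if it is a hyperbolic closed orbit or if, for $X$ or $-X$, it is partially hyperbolic with volume expanding central direction and its singularities, if any, are hyperbolic. A flow is {\em singular hyperbolic} if all its classes are. Our main result is the following.

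\begin{maintheorem}\label{thA}
Let $X\in{\mathcal X}^r(M)$, $1\leq r\leq\infty$. Suppose that every class of $X$ is either singular hyperbolic or, for $X$ or $-X$, partially hyperbolic with orientable central direction. Then the singular hyperbolic flows form an open and dense subset of a neighborhood of $X$ in ${\mathcal X}^r(M)$.
\end{maintheorem}

The classes may contain any number of singularities, expanding and contracting ones together. They may be accumulated by sinks, and they include the Cherry and the infinitely renormalizable contracting Lorenz dynamics. Theorem \ref{thA} is not the full conjecture of Palis, because it assumes partial hyperbolicity and orientability. The second assumption is the one in Peixoto's theorem, which corresponds to a normally attracting invariant surface. Removing it would require solving the density problem on non-orientable surfaces, which to our knowledge is open for $r\geq2$.

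We give three applications. The first extends the bound of \cite{mo} on the number of attractors to sets without volume expansion. An {\em attracting set} has the form $\bigcap_{s>0}X_s(U)$ for a compact neighborhood $U$ with $X_s(U)\subset int(U)$ for $s>0$. An {\em attractor} is a transitive attracting set.

\begin{clly}\label{c1}
Let $\Lambda=\bigcap_{s>0}X_s(U)$ be a partially hyperbolic attracting set of $X\in{\mathcal X}^r(M)$. Suppose that $E^c$ is orientable, which is automatic if $U$ is a ball. Then, on an open and dense subset of a $C^r$ neighborhood of $X$, all the classes in $U$ are singular hyperbolic, and the number of attractors in $U$ is finite and locally bounded.
\end{clly}

The second concerns the converse question above. An attractor is {\em $C^r$ robust} if the maximal invariant set in $U$ is transitive, and is not a closed orbit, for all $C^r$ nearby flows. A hyperbolic singularity is {\em $C^r$ stably non isolated} if its continuation is accumulated by nonwandering points for all $C^r$ nearby flows. It is {\em Lorenz-like} if its eigenvalues satisfy $\lambda_{ss}<\lambda_s<0<-\lambda_s<\lambda_u$.

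\begin{clly}\label{c2}
Let $\Lambda$ be as in Corollary \ref{c1}. If $\Lambda$ is a $C^r$ robust attractor, then its continuation is singular hyperbolic for an open and dense set of nearby flows. In any case, every $C^r$ stably non isolated singularity of $\Lambda$ is Lorenz-like.
\end{clly}

The third is the $C^r$ stability conjecture in this setting.

\begin{clly}\label{c3}
Suppose that every class of $X\in{\mathcal X}^r(M)$ is a hyperbolic closed orbit or, for $X$ or $-X$, partially hyperbolic with orientable central direction. If $X$ is $C^r$ structurally stable, then it satisfies Axiom A.
\end{clly}

The proof of Theorem \ref{thA} has four steps. First we prove a $C^\infty$ connecting lemma which needs no expansion. Either small perturbations sweep an orbit across intervals of a definite size, and a pigeonhole argument closes it up, or they do not, and a one-sided push shows that it was already asymptotically periodic. Second, we use this lemma to send all the separatrices to periodic orbits or sinks. Third, for such flows a distortion argument gives volume expansion for every invariant measure other than the obvious ones. Finally we expel the contracting singularities from the nontrivial classes.

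One-sided pushes go back to Peixoto \cite{pe}. They were used for Lorenz maps by Martens and de Melo \cite{mdm}, for diffeomorphisms with one-dimensional center by Gan and Shi \cite{gs}, and for geometric Lorenz attractors by Shi, Tian and Wang \cite{stw}, whose connecting lemma uses expansion. Our cross-sections are modeled on \cite{appv,am}. The third step adapts the one-dimensional arguments of Ma\~n\'e \cite{ma} and Misiurewicz (see \cite{dmvs}).

\section{Preliminaries}

A {\em block} is a set $U=U^+\setminus int(U^-)$, where $U^-\subset int(U^+)$ are compact regions with smooth, possibly empty, boundaries which the flow crosses transversally inwards. We write $\Lambda_Y$ for the maximal invariant set of $Y$ in $U$. Every class meeting $U$ is contained in $\Lambda_Y$. By Conley's theory \cite{co}, every class lies in a block whose maximal invariant set is as close to it as we wish.

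Partial hyperbolicity, orientability and volume expansion pass to nearby invariant sets of $C^1$ nearby flows, and the chain recurrent set is upper semicontinuous. Hence the singular hyperbolicity of all the classes in a block is an open condition. Smooth flows are dense in ${\mathcal X}^r(M)$. So Theorem \ref{thA} follows by applying the next statement to finitely many blocks, for $X$ or $-X$.

\begin{thm}\label{local}
Let $U$ be a block of a smooth flow $X$ such that $\Lambda_X$ is partially hyperbolic with orientable central direction. Then $X$ is a $C^\infty$ limit of flows for which every class in $U$ either is a hyperbolic closed orbit, or has volume expanding central direction and only hyperbolic singularities.
\end{thm}

We shall use the following result of \cite[Theorem B]{arh}. In this form it is also a case of \cite[Theorem C]{cy}, applied to the reversed flow.

\begin{thm}\label{arh}
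Let $K$ be a partially hyperbolic set without singularities of a $C^2$ three-dimensional flow, all of whose periodic orbits are hyperbolic and of saddle type. Then either $E^c$ is volume expanding on $K$, or $K$ contains a normally attracting torus on which the flow is equivalent to an irrational linear flow.
\end{thm}

From now on $X$ and $U$ are as in Theorem \ref{local}. After a perturbation, the singularities in $U$ are hyperbolic with nonresonant eigenvalues. The $E^s$-component of $X$ on $\Lambda_X$ is invariant and bounded, so it vanishes. Thus the strong stable manifold $W^{ss}(\sigma)$ tangent to $E^s$ meets $\Lambda_X$ only at $\sigma$.

There are therefore three kinds of singularities in $U$. The attracting ones, and those with $W^s(\sigma)=W^{ss}(\sigma)$, are classes by themselves. The others have eigenvalues $\lambda_{ss}<\lambda_s<0<\lambda_u$ with $\lambda_s+\lambda_u\neq0$, and we call them {\em saddles}. A saddle is {\em contracting} if $\lambda_s+\lambda_u<0$. Its {\em separatrices} are the two regular orbits in its unstable manifold. A hyperbolic periodic orbit in $U$ is a sink or a {\em periodic saddle}.

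Let $V=\bigcap_{|s|\leq T}X_s(U)$ with $T$ large. Orbits of flows near $X$ leave $V$ only through the surface $H=X_{-T}(\partial U^-)$, and then they leave $U$ forever. Extend $E^s\oplus E^c$ and the orientation of $E^c$ continuously to $V$. Write a $2$-vector as $\xi=\xi^c+\xi'$ according to the splitting $\wedge^2E^c\oplus(E^s\wedge E^c)$, and put
$$
\cK_a=\{\xi:\ \xi^c>0,\ |\xi'|\leq a|\xi^c|\}.
$$
This is a {\em convex} cone; here we use orientability. By domination, given a small $a$ we can choose $a'<a$ and $T$ so that, for $Y$ near $X$ and along orbit segments in $V$,
\begin{equation}\label{cone}
(\wedge^2DY_s)\,\cK_{a'}\subset\cK_a\qquad\text{for all }s\geq0 .
\end{equation}

Fix a small closed neighborhood $N\subset int(V)$ of the singularities of $U$ which contains no complete regular orbit. By Sternberg's theorem \cite{st} we can assume that $X$ is linear in smooth coordinates on the components of $N$ containing saddles. Let $\cY$ be the space of smooth flows close to $X$ and equal to $X$ on $N$. All our perturbations take place in $\cY$.

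\begin{defi}
A point or an orbit is {\em settled} if in the future it leaves $U$, or converges to an attracting singularity or to a hyperbolic periodic orbit. It is {\em resolved} if it is settled or converges to a saddle. A {\em skeleton} of $Y\in\cY$ is the union $F$ of the singularities in $U$ and the closures of some separatrices, each converging to a saddle or to a periodic saddle. We write $\cY_F$ for the set of flows in $\cY$ equal to $Y$ on $F$.
\end{defi}

The space $\cY_F$ is a Baire space. The proof of the Kupka--Smale theorem shows that, generically in $\cY_F$ near $Y$, all periodic orbits in $U$ are hyperbolic. Indeed, those outside $F$ leave $N\cup F$.

Our cross-sections will be rectangles with coordinates $(u,v)\in[-3,3]\times[-1,1]$. The {\em core} of a section is $\{|u|<1,|v|<1/2\}$. A vector is {\em horizontal} if $|dv|\leq|du|/10$, and {\em vertical} if $|du|\leq|dv|/10$. A horizontal vector is {\em positive}, or points to the {\em right}, if $du>0$.

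\begin{lemma}\label{sections}
Every $Y^0\in\cY$ has a finite family of sections, called {\em ordinary sections} (disjoint from $N$) and {\em entrances} (two for each saddle), such that the following holds for all $Y\in\cY$ near $Y^0$.
\begin{enumerate}
\item Each section has a continuous foliation by vertical curves, the {\em leaves}, which depends continuously on $Y$. Let $\pi(x)=\pi_Y(x)$ be the $u$-coordinate at which the leaf of $x$ meets $\{v=0\}$. The points of a leaf all leave $U$ or all have the same $\omega$-limit set. If one of them crosses a core at a large time $s$, the flow carries the whole leaf onto an arc of a leaf, of length at most $Ce^{-\lambda s}$.
\item Every regular orbit of $\Lambda_Y$ meets an ordinary core.
\item The region $|\pi|\leq2$ of each ordinary section is covered by finitely many strips. Each strip is either {\em terminal} (its points leave $U$ or converge to an attracting singularity), or is carried into a core in bounded time by a smooth holonomy map, called a {\em transition}. For some $\delta>0$, each set $\pi_Y^{-1}[y-\delta,y+\delta]$, $|y|\leq3/2$, lies in a strip which does not depend on $Y$.
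\item An entrance of $\sigma$ lies in $N$. The leaf $\{u=0\}$, called the {\em wall}, lies in $W^s(\sigma)$. Each side of the wall is terminal, or is carried into an ordinary core by a transition of the form
$$
(u,v)\mapsto\Psi(|u|^\alpha,v|u|^\beta),\qquad \alpha=-\lambda_s/\lambda_u<\beta=-\lambda_{ss}/\lambda_u ,
$$
where $\Psi$ is a smooth embedding and $\Psi(0,0)$ lies on a separatrix. The leaves of an entrance satisfy $|du|\leq C|u||dv|$.
\item Transitions map leaves into leaves and positive horizontal vectors to positive horizontal vectors. They contract the leaves, and the difference between two horizontal slopes at a point, by a factor $1/2$.
\item $Y\wedge\partial_u\in int(\cK_{a'})$, and every vector $w$ tangent to a section with $Y\wedge w\in\cK_a$ is positive horizontal.
\end{enumerate}
\end{lemma}

\begin{proof}
We put all sections in $V'=V\cap Y^0_{T'}(U^+)$ with $T'$ large. Orbits leave $V'$ only through $H$. This set misses a fundamental domain of each $W^{ss}_{loc}(\sigma)$, and on $V'\setminus N$ the vector field is almost tangent to $E^c$.

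If the orbit of $x$ stays in $V$, its leaf is the trace on the section of the flow-saturated strong stable manifold of $x$ \cite{hps}. For the other points we pull back by the flow a fixed smooth foliation of a neighborhood of $H\cap V'$ in $H$, almost tangent to $E^s\oplus\mathbb RY$. Pulled back stable cones shrink exponentially with the time spent in $V$. So the resulting line field is continuous in $(x,Y)$, and its integral curves are exponentially contracted while they stay in $V$. The field is smooth on the open set of escaping points, and elsewhere its only integral curves are the strong stable ones. Being uniquely integrable, it defines the foliation in (1).

The ordinary sections are small rectangles centered at points of $\Lambda_{Y^0}\setminus N$, with $\partial_u$ along $E^c$, suitably oriented, and $\partial_v$ along the leaf. Finitely many of them give (2).

Let $(\xi,\eta,\zeta)$ be linear coordinates at a saddle, corresponding to $\lambda_u,\lambda_{ss},\lambda_s$. Its entrances are $\{\zeta=\pm\zeta_0,\ |\xi|\leq3\epsilon\zeta_0,\ |\eta|\leq\epsilon\zeta_0\}$, with $u$ proportional to $\pm\xi$ and $v$ to $\eta$. We fix $\epsilon$ small and then take $\zeta_0$ small. An orbit in $V'$ converging to the saddle satisfies $|\eta|\leq C|\zeta|^{\lambda_{ss}/\lambda_s}$ near it, so it crosses the core of an entrance. Each side of a wall follows a separatrix, either out of $U$ or to an ordinary core. Integrating the linear flow gives the formula in (4). Where they exit $N$ the leaves satisfy $|d(|u|^\alpha)|\leq C|d(v|u|^\beta)|$, which gives the last assertion of (4).

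Consider a leaf of an ordinary section which neither leaves $U$ nor converges to an attracting singularity. It converges to a saddle or accumulates on a regular orbit. In both cases it is carried into a core, and so is a strip around it. Compactness gives (3). The transition times can be made as long as we wish, so (5) follows from domination. Item (6) holds if $a$ and the sections are small.
\end{proof}

An orbit followed by transitions can stay long near a saddle only after crossing an entrance close to its wall. We shall also use that a horizontal curve is short if and only if its image under $\pi$ is short, uniformly; this follows from compactness.

Let $d$ be the Euclidean distance in the coordinates $(u,v)$ on ordinary sections, and in the coordinates $(\log|u|,v)$ on each side of a wall.

\begin{lemma}\label{dist}
Let $z_0,\dots,z_k$ and $z'_0,\dots,z'_k$ be two orbits under the same transitions. Let $D$ and $D'$ be the factors by which these transitions multiply the $u$-components of two horizontal vectors at $z_0$ and $z_0'$. Then
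$$
|\log(D/D')|\leq C\Big(1+\sum_{j<k}d(z_j,z_j')\Big).
$$
If $z_0$ and $z_0'$ lie on the same leaf, then $d(z_j,z_j')\leq C2^{-j}$.
\end{lemma}

\begin{proof}
For one transition, the new slope and the logarithm of the factor are Lipschitz functions of the slope $\theta$ and of the point, for the distance $d$. This is clear for ordinary sections. For an entrance, with $u>0$, it holds because $(u,v)\mapsto(u^\alpha,vu^\beta)$ sends $(1,\theta)$ to
$$
\alpha u^{\alpha-1}\big(1,\ u^{\beta-\alpha}(\theta u+\beta v)/\alpha\big).
$$
By Lemma \ref{sections}(5) the differences of slopes satisfy $\Delta_{j+1}\leq\Delta_j/2+Cd(z_j,z_j')$. Summing gives the first assertion. The second follows from (4) and (5) of that lemma.
\end{proof}

\section{Proof of Theorem \ref{thA}}

We have to prove Theorem \ref{local}.

\subsection*{Step 1: a connecting lemma}

\begin{prop}\label{connect}
Let $F$ be a skeleton of $Y^0\in\cY$ and let $p\in U$. There are flows in $\cY_F$, arbitrarily close to $Y^0$, for which $p$ is settled or $\omega(p)\subset F$.
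\end{prop}

\begin{proof}
Suppose that a neighborhood $\cO$ of $Y^0$ in $\cY_F$ contains no such flow. We can assume that Lemma \ref{sections} applies on $\cO$. For flows in $\cO$ the orbit of $p$ never meets a wall or a terminal strip.

An {\em $\epsilon$-sweep} is a path of flows $Y$ in $\cO$, with a continuous choice of times at which the orbit of $p$ lies in a fixed core, along which $\pi_Y$ of this point ranges over an interval of length $\epsilon$. Let $S_\epsilon$ be the closed set of flows every neighborhood of which contains $\epsilon$-sweeps with arbitrarily large times.

\medskip\noindent{\bf Case I: some $S_\epsilon$ has interior.}
Let $\cO_0$ be this interior. Given $\cO_j$, choose an $\epsilon$-sweep in it whose times are much larger than those used before. Let $y_j$ be the midpoint of the swept interval. Let $\cO_{j+1}\subset\cO_j$ be a neighborhood of a flow realizing $y_j$, so small that on it this crossing persists, at bounded times and with $\pi$-value within $\epsilon/10$ of $y_j$.

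There are $j<l$ for which the sections coincide and $|y_j-y_l|<\epsilon/10$. The $l$-th sweep takes place in $\cO_{j+1}$, so along it the difference between the $\pi$-values of the two crossings changes sign. For some flow in $\cO$, therefore, the orbit of $p$ crosses one leaf twice, at distant times. This leaf is contracted into itself. So $p$ lies in the strong stable manifold of a periodic orbit $\gamma$, which is disjoint from $F$.

Perturb near a point of $\gamma\setminus N$ by a field which vanishes on the local strong stable surface of $\gamma$ and changes its central multiplier. If the support is small, the orbit of $p$ does not change. Now $\gamma$ is hyperbolic and $p$ is settled, a contradiction.

\medskip\noindent{\bf Case II: no $S_\epsilon$ has interior.}
By Baire's theorem there is $Y\in\cO$, outside all the sets $S_{1/m}$, whose periodic orbits in $U$ are hyperbolic. Let $x_0$ be a point where the orbit of $p$ crosses a core. Define $x_{k+1}=P_k(x_k)$, where $P_k$ is a transition given by Lemma \ref{sections}(3) for $y=\pi(x_k)$, or by (4) if $x_k$ is in an entrance. For $Y'$ near $Y$ define $x_k(Y')$ by the same transitions.

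Given $\epsilon<\delta$, there is a convex neighborhood of $Y$ on which all the $x_k(Y')$ are defined and continuous, and
\begin{equation}\label{calm}
|\pi_{Y'}(x_k(Y'))-\pi_Y(x_k)|<\epsilon\qquad\text{for all }k.
\end{equation}
This follows by induction on $k$. For bounded $k$ it is continuity, and for large $k$ a failure of (\ref{calm}) would be an $\epsilon$-sweep. At an entrance $x_k(Y')$ stays on one side of the wall, because it never meets the wall.

Some subsequence of the $x_k$ converges to a point $y\notin F$ of an ordinary section. Otherwise the orbit segments between consecutive ordinary sections would accumulate only on $F$, and $\omega(p)\subset F$. Take a small flow box around $y$, disjoint from $N\cup F$. Let $Z=\rho\,\partial_u$, where $\rho\geq0$ is supported in the box and $\rho(y)>0$, and put $Y^t=Y+tZ$. If $x(t)=Y^t_{s(t)}(x)$ stays in a section, then
$$
Y^t\wedge x'(t)=\int_0^{s(t)}(\wedge^2DY^t_{s(t)-\tau})\,(Y\wedge Z)(Y^t_\tau(x))\,d\tau .
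$$
By (\ref{cone}) the integrand lies in $\cK_a\cup\{0\}$, so there is no cancellation. Hence $x'(t)$ is zero or positive horizontal. Moreover there are $c,r_0>0$ such that $|x'(t)|\geq c$ whenever $x(t)$ is the endpoint of a transition and lies within $r_0$ of $y$.

Write $x_k(t)=x_k(Y^t)$. The curves $x_k(t)$, $|t|\leq t_0$, are horizontal. By (\ref{calm}) they are as short as we wish, uniformly in $k$, if $t_0$ is small.

Fix $n$. For $k\geq n$ and $|t|,|t'|\leq t_0$, let $x_k(t,t')$ be the image of $x_n(t)$ by the transitions $P_n,\dots,P_{k-1}$ of the flow $Y^{t'}$. We check by induction on $k$ that it is defined. If $x_k(t,t')$ is defined, it moves horizontally to the right with each of $t$ and $t'$. So its $u$-coordinate lies between those of $x_k(-t_0)$ and $x_k(t_0)$, and it is joined to $x_k(-t_0)$ by a horizontal curve. It is therefore close to $x_k$, and on the same side of the wall in the case of an entrance. Thus $P_k$ applies to it and to its leaf.

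Choose $n<m$ far along a subsequence on which $x_k\to y$ and both sequences $x_k(\pm t_0)$ converge. Let $Q=P_{m-1}\circ\dots\circ P_n$ for the flow $Y$. The horizontal curve $x_m(t_0,t')$, $0\leq t'\leq t_0$, has length at least $ct_0$. It goes from $Q(x_n(t_0))$ to $x_m(t_0)$, and the latter point is as close to $x_n(t_0)$ as we wish. Consequently
$$
\pi(Q(x_n(t_0)))<\pi(x_n(t_0)),\qquad\text{and likewise}\qquad \pi(Q(x_n(-t_0)))>\pi(x_n(-t_0)).
$$
So $Q$ induces a continuous increasing map of the interval $[\pi(x_n(-t_0)),\pi(x_n(t_0))]$ into itself. Every orbit of this map converges to a fixed point, and $Q$ contracts the leaves. Hence $p$ converges to a periodic orbit of $Y$, which is hyperbolic. This is a contradiction.
\end{proof}

\subsection*{Step 2: settling the separatrices}

Let $z$ be a point where a separatrix $\Gamma$ crosses an ordinary core. Take a small rectangle around $z$ in the section, and a thin flow box ending at it. To {\em push $\Gamma$ to the right} is to add $t\rho\,\partial_u$, where $t>0$ and $\rho\geq0$ is supported in the box and positive somewhere on $\Gamma$. This composes the holonomy of the box with a map $G_t$ which moves points to the right along the lines $v=const$, and which does move $z$. The box can avoid any compact set not containing $z$.

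If $\Gamma$ converges to a saddle, the orbits just on its right go on along a well defined separatrix, and they are again on its right. A {\em loop} is a cycle of separatrices followed in this way, on the right or on the left. The two cases are symmetric and we discuss the first. If $\Gamma$ belongs to a loop, shift $\pi$ so that $\pi(z)=0$. The return map $Q$ to the rectangle is defined on a strip $0<\pi<\eta$, and $Q(x)\to z$ as $\pi(x)\to0$. It induces an increasing map $h$ on $(0,\eta)$.

\begin{lemma}\label{trap}
Suppose that $h(y)<y$ for some $y\in(0,\eta)$. After a small push to the right, and for all flows near the resulting one, $\Gamma$ is not chain recurrent and converges to a periodic orbit.
\end{lemma}

\begin{proof}
Let $R=\{0<\pi\leq y\}$. For small $t>0$, the set $G_t(Cl(Q(R)))$ is a compact subset of $int(R)$ containing $G_t(z)$. So the new return map sends some compact strip $R'\subset R$ into its interior, and $\Gamma$ enters $R'$. These conditions are open. The orbits of $R'$ form a trapping region which does not contain the beginning of $\Gamma$. The return map is increasing on the leaves, so these orbits converge to periodic ones.
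\end{proof}

Call $Y\in\cY$ {\em tame} if its periodic orbits in $U$ are hyperbolic, its separatrices are resolved, and resolved points are dense in $U$. A tame flow has the following one-dimensional model.

In each section take an interval of leaves which contains the core, lies in $|\pi|\leq2$, and has resolved endpoints. Let $I$ be the disjoint union of these intervals. Cut $I$ at finitely many resolved points, including the walls, so that each piece lies in one strip or on one side of a wall. Choose one such strip for each piece. This defines a map $P$ on the sections and a quotient map $f$ on the nonterminal pieces. On each of them $f$ is increasing and extends continuously to the closure.

Let $\cC$ consist of the endpoints of the pieces and their iterates under all these extensions. Each point of $\cC$ lies on the forward orbit of one of finitely many resolved leaves or separatrices. So $\cC$ is finite, apart from sequences converging to finitely many periodic sinks. The maximal intervals of continuity of $f^n$ are mapped onto intervals with endpoints in $\cC$. This gives the Markov property:

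\begin{description}
\item[(M)] If an interval $J\subset I\setminus\cC$ contains $f^n(x)$, then $f^n$ maps an interval containing $x$ homeomorphically onto $J$. We call it the {\em pullback} of $J$.
\end{description}

\begin{lemma}\label{dense}
For a tame flow, settled leaves are dense in $I$.
\end{lemma}

\begin{proof}
Let $\mathcal J$ be the finite family of components of $I\setminus\cC$ without settled leaves. Let $L$ be an open interval without settled leaves. The resolved leaves of $L$ are preimages of walls. Between two of them there is a maximal interval of continuity of some $f^n$, and its image covers a member of $\mathcal J$. So $L$ compactly contains an interval mapped homeomorphically onto a member of $\mathcal J$.

If such an $L$ exists, then $\mathcal J$ is nonempty, and we can apply this observation repeatedly to its members. We find $J\in\mathcal J$ and an interval compactly contained in $J$ which some iterate of $f$ maps onto $J$. This interval contains a periodic leaf, which is settled. This is a contradiction.
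\end{proof}

Call a flow {\em good} if it is tame and all its separatrices are settled.

\begin{prop}\label{good}
Good flows are dense in $\cY$.
\end{prop}

\begin{proof}
In a given open subset of $\cY$, choose $Y^0$ with the largest possible number of settled separatrices. Let $F_0$ be the skeleton formed by those which converge to periodic saddles. In a neighborhood $\cO$ of $Y^0$ in $\cY_{F_0}$ the settled separatrices stay settled. Therefore no other separatrix is settled for any flow in $\cO$. By Lemma \ref{trap} and the Kupka--Smale property, every loop of every flow in $\cO$ satisfies $h(y)\geq y$.

We claim that if $F$ is a skeleton of a flow in $\cO$ and $\omega(p)\subset F$, then $p$ is resolved. Otherwise $\omega(p)$ is not a closed orbit. It contains no periodic saddle, since it would then contain a point of its unstable manifold outside $F$. So the orbit of $p$ follows a loop arbitrarily closely, infinitely often. Since $h(y)\geq y$, it must move away from the loop between these approaches. It then visits each small interval $[y,h(y)]$ infinitely often, so $\omega(p)$ meets the rectangle in an infinite set. This is impossible for a subset of $F$.

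Apply Proposition \ref{connect} in turn to each unsettled separatrix, with $p$ on the local unstable manifold in $N$. By the claim the separatrix can be made to converge to a saddle, and we add it to the skeleton. Let $F$ be the final skeleton. By Proposition \ref{connect} and the claim, the flows having a resolved point in a given open subset of $U$ are dense in $\cO\cap\cY_F$. They form an open set. Baire's theorem gives a tame $Y\in\cO\cap\cY_F$.

Suppose that $Y$ has an unsettled separatrix. We shall settle some unsettled separatrix by a push away from $F_0$, which is a contradiction. Starting from the given one, follow the orbits on its right from separatrix to separatrix. We reach either a settled separatrix or a loop.

In the first case let $\Gamma'$ be the settled separatrix and $\Gamma$ the previous one. There are settled leaves arbitrarily close to $z\in\Gamma$, on its right, whose forward orbits avoid a fixed small box. This is clear if $\Gamma'$ leaves $U$ or converges to a sink. If $\Gamma'$ converges to a periodic saddle $\gamma$, take a settled leaf close to $\gamma$ on its right, by Lemma \ref{dense}, and pull it back along $\gamma$, $\Gamma'$ and $\Gamma$. A small push puts $\Gamma$ on one of these leaves.

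In the second case let $\Gamma$ belong to the loop. Since periodic orbits are hyperbolic, $h(y)>y$ on $(0,\eta)$. Take a settled leaf $w\in(0,\eta)$, and push $\Gamma$ to the right in a box which avoids the forward orbit of that leaf. Keep the unperturbed $\pi$. The successive crossings of $\Gamma$ are $z_0(t)=G_t(z)$ and $z_{j+1}(t)=G_t(Q(z_j(t)))$. They satisfy
$$
\pi(z_0(t))>0,\qquad \pi(z_{j+1}(t))\geq h(\pi(z_j(t))).
$$
Given $t_0>0$, we thus have $\pi(z_j(t_0))\geq w$ for some $j$. On the other hand $z_i(t)\to z$ as $t\to0$, for each $i\leq j$. By continuity $\pi(z_i(t))=w$ for some $i\leq j$ and $t\in(0,t_0]$. For this $t$ the separatrix $\Gamma$ is settled.
\end{proof}

\subsection*{Step 3: volume expansion}

In this step $Y$ is good. By Lemma \ref{dense} we can choose all the cut points of $I$, other than the walls, to be settled. Note that the iterates of finitely many settled leaves stay at a positive distance from the walls.

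\begin{lemma}\label{return}
Suppose that one side of a wall is followed by a separatrix converging to a periodic saddle. Then a neighborhood of the wall on that side is a union of intervals $J_n$, $n\geq n_0$, and of their endpoints, with the following property. Every first return of $P$ to the strip over $J_n$ multiplies the $u$-component of horizontal vectors by at least $2$.
\end{lemma}

\begin{proof}
Write $|c|$ for the length of a horizontal curve $c$, write $\|c\|$ for its length in the distance $d$, and put $c_i=P^i(c)$. The constants $C$ below do not depend on $n$, and $\asymp$ means equality up to such a constant factor.

\medskip\noindent{\em Curves near a wall.}
Consider any side of a wall followed by a separatrix which converges to a periodic saddle. Fix a small $d_1>0$. Let $c$ be a horizontal curve very close to the wall on that side, and let $g$ be a horizontal curve joining it to the wall. The iterates of $g\cup c$ follow the separatrix and then the periodic saddle, along which they grow geometrically. Let $e$ be the first time at which their length exceeds $d_1$. At the times $1,\dots,e$ they are far from the walls, and their lengths have a bounded sum. By Lemma \ref{dist} the ratio $|c_i|/|g_i|$ changes by a bounded factor during these times. If $|u|$ ranges over $[u_1,u_2]$ on $c$, then $|c_1|/|g_1|\asymp(u_2/u_1)^\alpha-1$. Therefore
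\begin{equation}\label{bound}
\|c\|\leq C\log(u_2/u_1)\leq C\,|c_i|/|g_i|\qquad(1\leq i\leq e).
\end{equation}

\medskip\noindent{\em The intervals.}
Suppose that the given side is the right one. The one-sided $f$-orbit of the wall lands on a point $q$, of one-sided period $k$, which is repelling. Take a settled leaf $b>q$ very close to $q$. Let $J_*$ be the fundamental interval of $f^k$ with right endpoint $b$. Its successive pullbacks along the orbit of the wall are adjacent intervals $J_n$ converging to the wall. We have $f^m(J_n)=J_*$ for some $m=m(n)$, before the time $e$ above. By (\ref{bound}) and Lemma \ref{dist}, $P^m$ has bounded distortion on horizontal curves over $J_n$.

Fix $n$ large and put $J=J_n$. The closure of $J$ is disjoint from $\cC$, and the orbits of its endpoints never enter $J$. Consider a first return to $J$, at time $l$; then $l>m$. By (M) we have pullbacks $W_0,W_1,\dots,W_l=J$. None of $W_0,\dots,W_{l-1}$ contains an endpoint of $J$. It follows that $W_0\subset J$ and that $W_1,\dots,W_l$ are pairwise disjoint. No $W_j$ contains a point of a given finite set of settled leaves, once $n$ is large. So, by Lemma \ref{dense},
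\begin{equation}\label{small}
\max_j|W_j|\to0\quad\text{as }n\to\infty,\text{ uniformly over all first returns.}
\end{equation}

\medskip\noindent{\em Two horizontal curves $c,c'$ over the same $W_j$ have comparable lengths.}
Iterate them up to $J$ and then on to $J_*$. By Lemma \ref{dist}, corresponding points of $c_i$ and $c_i'$ are at distance at most $C_02^{-i}$. Stop at the first $i$ for which $\|c_i\|$ or $\|c'_i\|$ exceeds $10\,C_02^{-i}$, or on reaching $J_*$. The earlier $d$-lengths have a bounded sum, so $|c|/|c'|\asymp|c_i|/|c_i'|$ by Lemma \ref{dist}.

Over the fixed interval $J_*$ the last ratio is bounded above and below. In the other case the endpoints of the two curves are close compared with their $d$-lengths, so $\|c_i\|\asymp\|c'_i\|$. This gives $|c_i|\asymp|c_i'|$ in an ordinary section. It does so in an entrance as well, because there the length is comparable to $u_2\min\{1,\log(u_2/u_1)\}$. The assertion follows.

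\medskip\noindent{\em Bounded distortion.}
Let $c$ be a horizontal curve over $W_0$. By the last paragraph, the strip over $W_j$ has area at least $|c_j|/C$. These strips are disjoint for $j\geq1$, so $\sum_{j\leq l}|c_j|\leq C$.

We have $\|c_j\|\leq C|c_j|$ unless $c_j$ is very close to a wall. Suppose that it is, and that $j<l$. The separatrix on that side converges to a periodic saddle. Indeed, otherwise $c_j$ would follow it out of $U$ or to a sink, and would not return to $J$. Let $e$ be the corresponding time defined above. No visit close to a wall occurs at the times $j+1,\dots,j+e$. Hence $j+e<l$, and different $j$ give different $j+e$. By (\ref{small}) we have $|c_{j+e}|<d_1/2$, so (\ref{bound}) gives $\|c_j\|\leq C|c_{j+e}|$. Thus $\sum_{j<l}\|c_j\|\leq C$, and $P^l$ has bounded distortion on $c$.

\medskip\noindent{\em Conclusion.}
Extend $c$ to a horizontal curve $\hat c$ over $J$. The factor of the return is comparable to $|c_l|/|c|\asymp|\hat c|/|c|$. Since $P^m$ has bounded distortion on $\hat c$, this is comparable to $|\hat c_m|/|c_m|$. Here $\hat c_m$ lies over $J_*$, while $|c_m|\to0$ by (\ref{small}). So the factor exceeds $2$ when $n$ is large.
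\end{proof}

For an invariant probability $\mu$ on $\Lambda_Y$ put $\chi(\mu)=\int\log|\det DY_1|E^c|\,d\mu$.

\begin{prop}\label{expand}
A good flow has finitely many periodic sinks in $U$. Moreover $\chi(\mu)>0$ for every ergodic measure $\mu$ on $\Lambda_Y$ which is not carried by a closed orbit.
\end{prop}

\begin{proof}
The basin of an attracting irrational torus is open and has no resolved points, so there are no such tori in $U$. By Theorem \ref{arh}, $E^c$ is volume expanding on every compact invariant subset of $\Lambda_Y$ without singularities or sinks.

Only finitely many periodic sinks pass very close to a wall. On a side as in Lemma \ref{return}, this is because an orbit which returns periodically to $J_n$ is not a sink, and because $\cC$ and the endpoints of the $J_n$ account for finitely many sinks. On any other side, the nearby points all leave $U$ or converge to one sink. Hence infinitely many sinks would accumulate on a compact invariant set without singularities or sinks. Volume expansion on that set extends to nearby orbits, a contradiction.

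If the support of $\mu$ has no singularities, then $\chi(\mu)>0$ by the first paragraph, since this support contains no sink. Otherwise it contains a saddle. Then $\mu$ gives positive measure to the orbits crossing arbitrarily close to one of its walls, on a fixed side. The corresponding separatrix lies in the support, so it converges to a periodic saddle. Settled orbits have measure zero. Therefore a typical orbit crosses the strip over some $J_n$, with $n$ large, with a positive frequency $\kappa$.

These crossings are visits of its $P$-orbit, because each is followed by a long stay near the saddle. Between two of them, the jacobian along $E^c$ equals, up to a factor bounded independently of the two times, the growth of the $u$-component of a vector in $E^c$ tangent to the entrance. Lemma \ref{return} gives $\chi(\mu)\geq\kappa\log2$.
\end{proof}

\subsection*{Step 4: expelling the contracting saddles}

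\begin{prop}\label{loop}
Let $Y$ be good and let $\Gamma$ be a chain recurrent separatrix of a saddle $\sigma$. Then $Y$ is a limit of flows in $\cY$ for which $\Gamma$ converges to $\sigma$.
\end{prop}

\begin{proof}
The separatrix $\Gamma$ converges to a periodic saddle $\gamma$, and there are arbitrarily fine chains from $\gamma$ to $\sigma$. For closed orbits in $U$ write $a\to a'$ if $W^u(a)$ meets $W^s(a')$. Let $\cA$ consist of $\gamma$ and the closed orbits reached from it by finitely many arrows, and put
$$
B=Cl\Big(U\cap\bigcup_{a\in\cA}W^u(a)\Big).
$$
We first show that $\sigma\in\cA$. Add to $\cC$ the leaves through the finitely many periodic sinks, and their iterates; (M) still holds.

We claim that every $y\in B$ satisfies one of the following:
\begin{enumerate}
\item[(i)] $y$ leaves $U$;
\item[(ii)] $y$ converges to a sink, which then belongs to $\cA$ because its basin is open;
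\item[(iii)] the orbit of $y$ crosses a leaf which meets $W^u(a)$, for a periodic saddle $a\in\cA$;
\item[(iv)] $y$ is a saddle in $\cA$.
\end{enumerate}
This is true on the closure of a separatrix of a saddle in $\cA$, and on the leaves meeting it, since the separatrix is settled. So let $y=\lim y_k$ with $y_k\in W^u(a_k)$, where the $a_k\in\cA$ are periodic saddles.

The past of $y_k$ contains a $P$-orbit which converges backwards to a possibly one-sided periodic orbit of $f$ lying on $a_k$. Let $z_k$ be its last point before $y_k$. We can assume $z_k\to z$. Then $y$ is on the forward orbit of $z$, or $y$ converges to an attracting singularity, or $z$ is on a wall of a saddle $\sigma'$ and $y$ is $\sigma'$ or lies on one of its separatrices. Suppose that $z$ neither leaves $U$ nor converges to a sink. It suffices to show that the leaf of $z$ meets $W^u(a)$ for some $a\in\cA$. Note that this gives $\sigma'\in\cA$ in the third case.

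The set $\cC$ is finite near $\pi(z)$. So either $\pi(z_k)=\pi(z)$ for some $k$, and we are done, or $\pi(z_k)$ lies in a component $J$ of $I\setminus\cC$ whose closure contains $\pi(z)$. Pull $J$ back along the past of $z_k$, together with its endpoints. In the remote past we are iterating an increasing inverse branch of a power of $f$, and the preimages of $\pi(z_k)$ converge to its fixed point on $a_k$. The preimages of $\pi(z)$ converge to a fixed point as well. It is the same one. Indeed, the fixed points are hyperbolic, so those adjacent to the one on $a_k$ are sinks. But $J$ contains no leaf of a sink, and $\pi(z)$ is not such a leaf.

Thus a remote preimage of $\pi(z)$ is a leaf meeting $W^u_{loc}(a_k)$. Follow it forwards. If it meets no wall before reaching $\pi(z)$, the leaf of $z$ meets $W^u(a_k)$. If it meets the wall of a saddle, then that saddle is in $\cA$, and the leaf of $z$ meets one of its separatrices. The claim is proved.

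For a set $O$ let $\omega(O)$ be the set of limits of $Y_{s_k}(x_k)$ with $x_k\in O$ and $s_k\to\infty$. Every $y\in B$ has a neighborhood $O$ with $\omega(O)\cap U\subset B$. This is clear in cases (i) and (ii). In case (iii) all nearby leaves meet $W^u(a)$, and leaves are uniformly contracted while they stay in $V$. In case (iv) the orbits of $O$ leave a neighborhood of $y$ along its separatrices, to which the previous cases apply, and the later they leave the closer they are to the separatrices.

By compactness, $B\cup U^-$ has a neighborhood $O$ with $\omega(O)\subset B\cup U^-$. So $\omega(O)$ is an attracting set containing $\gamma$, and arbitrarily fine chains from $\gamma$ cannot leave it. Hence $\sigma\in B$, and by the claim $\sigma\in\cA$.

Take a shortest sequence $\gamma=a_0\to a_1\to\dots\to a_m=\sigma$. No two consecutive terms are singularities. The intersections issuing from periodic saddles are transverse, by partial hyperbolicity. Suppose that $a_i$ is a singularity, $0<i<m$. Then $W^u(a_{i-1})$ crosses $W^s(a_i)$. So it contains a horizontal curve ending on the separatrix which goes from $a_i$ to $a_{i+1}$. A small push of this separatrix, toward the side opposite to the curve, makes $W^u(a_{i-1})$ cross $W^s(a_{i+1})$. Perform these pushes in disjoint boxes which avoid $Cl(\Gamma)$ and the other connections.

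By the inclination lemma, $W^u(\gamma)$ now crosses $W^s(\sigma)$ along some orbit. Hence leaves of $W^s(\sigma)$ accumulate on the leaf of a point of $\Gamma$. Their forward orbits follow $\Gamma$, $\gamma$ and that orbit, so they avoid a fixed small box. A last push puts $\Gamma$ on one of them.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{local}]
For a separatrix, not being chain recurrent is an open condition. In a given neighborhood of $X$ in $\cY$, choose a flow for which the number of separatrices of contracting saddles that are not chain recurrent is as large as possible. By Proposition \ref{good} we can take it to be a good flow $Y$.

Suppose that a separatrix $\Gamma$ of a contracting saddle is chain recurrent for $Y$. By Proposition \ref{loop}, a small perturbation makes it homoclinic. Then $\Gamma$ is a loop, on one of its two sides. The return to the entrance takes a point at distance $|u|$ from the wall to one at distance $O(|u|^\alpha)$, with $\alpha>1$. By Lemma \ref{sections}(4), $h(y)<y$ for small $y$. By Lemma \ref{trap}, after a further small push $\Gamma$ is not chain recurrent. This contradicts maximality.

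So every contracting saddle of $Y$ is a class by itself. The closed orbits of $Y$ in $U$ are hyperbolic. Let $K$ be a class in $U$ which is not a closed orbit. Its closed orbits are periodic saddles and saddles with $\lambda_s+\lambda_u>0$. Together with Proposition \ref{expand}, this shows that $\chi(\mu)>0$ for every ergodic measure on $K$. Since $\log|\det DY_1|E^c|$ is continuous and $K$ is compact, $E^c$ is volume expanding on $K$. This proves Theorem \ref{local}, and with it Theorem \ref{thA}.
\end{proof}

\section{Proof of the corollaries}

\begin{proof}[Proof of Corollary \ref{c1}]
The bundle $E^c$ extends to a neighborhood of $\Lambda$, which contains $X_T(U)$ for $T$ large. If $U$ is a ball then so is $X_T(U)$, and $E^c$ is orientable. The set $\Lambda$ is the maximal invariant set of a block with $U^-=\emptyset$, so the first assertion follows from Theorem \ref{local}.

L\'opez \cite{lo}, extending \cite{mo}, proved that a singular hyperbolic set has a neighborhood in which the number of attractors of nearby flows is bounded. The same is obvious for a hyperbolic closed orbit. Cover the chain recurrent set in $U$ by finitely many blocks whose maximal invariant sets lie in such neighborhoods. Every attractor in $U$ of a nearby flow lies in one of them, and the second assertion follows.
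\end{proof}

\begin{proof}[Proof of Corollary \ref{c2}]
The continuation of a robust attractor is a class, so the first assertion follows from Corollary \ref{c1}. Let $\sigma$ be $C^r$ stably non isolated. Its continuation always lies in a class which is not a closed orbit, so it is a saddle. By Theorem \ref{local} it satisfies $\lambda_s+\lambda_u>0$ for a dense set of nearby flows. If $\lambda_s+\lambda_u\leq0$ held for $X$, the strict inequality $\lambda_s+\lambda_u<0$ would hold on an open set of nearby flows. Hence $\sigma$ is Lorenz-like.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c3}]
The case $r=1$ is contained in \cite{ha}, so let $r\geq2$. A $C^r$ structurally stable flow is Kupka--Smale \cite{rob}. Suppose that a singularity $\sigma$ of $X$ is not a class by itself. The number of such singularities is the same for all nearby flows, and the other singularities remain classes by themselves. So the continuation of $\sigma$ is never a class by itself, and it has a chain recurrent separatrix, after reversing time if necessary.

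By Proposition \ref{good}, for some nearby flow this separatrix converges to a periodic orbit. By structural stability, $X$ also has a chain recurrent separatrix converging to a periodic orbit. By transversality this orbit is a sink, which contradicts chain recurrence.

So every class of $X$ is a hyperbolic closed orbit, or has no singularities, sinks or sources. No class is an irrational torus, because $X$ is equivalent to a singular hyperbolic flow by Theorem \ref{thA}. By Theorem \ref{arh} every class of $X$ is hyperbolic. Hence the chain recurrent set is hyperbolic, and $X$ satisfies Axiom A.
\end{proof}

\end{document}
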